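\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem*{Notation}{Notation}
\theoremstyle{plain}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{Theoremx}{Theorem}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\BB}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pic}{\operatorname{Pic}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Nodal rational curves in all large ample classes on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
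Let $X$ be any complex projective K3 surface of Picard rank at most $19$. We prove that all but finitely many classes in any closed subcone of the ample cone contain integral nodal rational curves, and that their number is exponential in the degree. No genericity is assumed. The curves are glued from long chains of approximate $(-2)$-curves, which Ratner's theorem provides on $X$, and a probabilistic argument shows that they can be chosen nodal.
\end{abstract}

\maketitle

\section{Introduction}

Chen \cite{chen} showed that every multiple of the polarisation of a generic K3 surface contains an integral nodal rational curve. Chen, Gounelas and Liedtke \cite{generic} extended this to positive enough classes on generic K3 surfaces polarised by a lattice of rank two. In both results the surface has to lie in an unspecified open set that depends on the class, so they do not apply to a given surface, for instance to one defined over a number field. We prove the following.

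\begin{thmA}
Let $X$ be a complex projective K3 surface of Picard rank at most $19$, and let $\mathcal K\subset\Pic(X)_\RR$ be a closed cone whose nonzero elements are ample. Then there is $c>0$ such that, for all but finitely many $L\in\mathcal K\cap\Pic(X)$, the linear system $|L|$ contains at least $\exp(c\sqrt{L^2})$ integral nodal rational curves.
\end{thmA}

For primitive $L$ the Yau--Zaslow formula \cite{beauville} shows that this order of growth is optimal. The nodes of an integral nodal curve on a K3 surface can be smoothed independently \cite{tannenbaum}. With the Lefschetz principle, we obtain that all the Severi varieties of these classes are non-empty, and in particular the following.

\begin{corB}
Let $(X,H)$ be a polarised K3 surface of Picard rank at most $19$ over an algebraically closed field of characteristic zero. For all large $n$ and all $0\le g\le 1+n^2H^2/2$, there is an integral nodal curve of geometric genus $g$ in $|nH|$.
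\end{corB}

It is conjectured that every polarised K3 surface $(X,H)$ has infinitely many integral rational curves in multiples of $H$, see \cite[Chapter 13]{huybrechts}. Corollary B proves a strong form of this in characteristic zero, except for the countably many surfaces of Picard rank $20$. Our method does not apply to those, because their periods form a discrete subgroup of $\CC$.

That every complex projective K3 surface has infinitely many rational curves was proved in \cite{curves}, after \cite{bht,liliedtke}. The closest result to ours is \cite[Theorem C]{curves}: in Picard rank at least two, a primitive ample class contains an integral rational curve if it does so on a general deformation with the same Picard lattice. These arguments use specialisation and give no control of the singularities. We work on the fixed surface instead.

The proof has three parts. By Verbitsky's application of Ratner's theorem \cite{verbitsky,erratum}, $X$ is isomorphic, in many ways, to a small deformation of a K3 surface that carries a convenient configuration of $(-2)$-curves. (The same source of flexibility is used for the Oka property in \cite{xiezhao}.) These curves do not survive on $X$, but a tree of them can be glued to an immersed rational curve if its total period vanishes and its partial periods are small. In Section \ref{sec:trees} we prove this uniformly in the size of the tree. It is an analytic version of the smoothing argument of Bogomolov--Mumford and Mori--Mukai \cite{morimukai}. The main difficulty is that the resulting curves have unboundedly many nearly parallel sheets, and there is no parameter with which to put them in general position. In Section \ref{sec:random} we reorder the components at random and show that tangencies and triple points are then unlikely. In Section \ref{sec:proof} we build trees of any prescribed large class.

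\begin{Notation}
A K3 surface comes with a nonzero holomorphic $2$-form $\sigma$. The \emph{period} of a class $\beta$ is $Z(\beta)=\frac1{2\pi i}\int_\beta\sigma$. We write $a\asymp b$ if $|a/b|$ is bounded above and below by positive constants, and $a\approx b$ if $|a/b-1|\le1/100$.
\end{Notation}

\section{Trees of $(-2)$-curves}\label{sec:trees}

In this section we construct immersed rational curves from trees, and estimate how they respond to a change in the tree.

\subsection{A model surface}

Let $M$ be the orthogonal sum of the negative definite root lattice $A_3$, with simple roots $A,C_0,B$ in this order, and the lattice with basis $F_1,\dots,F_7$, where $F_i^2=0$ and $F_iF_j=2$ for $i\ne j$. It has signature $(1,9)$. Put $C_i=F_i-A-C_0-B$ and $F=\sum F_i$. Fix $\omega_0\in M_\RR$ very close to $F$ and positive on $A,C_0,B$.

\begin{Lemma}\label{lem:model}
Let $X_0$ be a K3 surface with $\Pic(X_0)=M$ on which $\omega_0$ is K\"ahler. Then $A,B,C_0,\dots,C_7$ are smooth rational curves. Each $C_i$ meets each of $A$ and $B$ transversely in one point, and there are no other intersections.
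\end{Lemma}

\begin{proof}
Write a root as $a+f$ with $a\in A_3$ and $f\in\sum\ZZ F_i$. Since $4\mid f^2$, we have $a\neq0$ and so $f^2\ge0$. As $F$ is nef, $f$ lies in the closed positive cone whenever the root is effective. Hence each $F_i$ is nef. The roots orthogonal to $F$ have $f=0$, so $A,C_0,B$ are irreducible. Those orthogonal to $F_i$ have $f\in\ZZ F_i$. So $A,C_0,B$ lie in a fibre of type $I_4$ of $|F_i|$, whose fourth component is $C_i$. Finally $C_iC_j=0$ for $i\ne j$.
\end{proof}

Fix such a pair $(X_0,\sigma_0)$. Constants depending only on it are called \emph{absolute}. Let $(X_t,\sigma_t)$ be the universal local deformation of the pair, with a smooth family of Hermitian metrics. A \emph{chart} on a K3 surface $(X,\sigma)$ is an isomorphism with some $(X_t,\sigma_t)$. Each chart gives a metric on $X$ and ten classes in $H^2(X,\ZZ)$.

Let $R$ be one of the ten curves. Near $R$ the family is pulled back from the simultaneous resolution of an ordinary double point \cite{burnswahl}, so it retracts holomorphically onto $R$. Over a disc in $R$ with coordinate $x$, choose a section of the retraction that is holomorphic in $t$ and equals $R$ for $t=0$. Integrating $\sigma_t$ along the fibres from this section gives coordinates with $\sigma_t=dp\wedge dx$. On overlaps, the forms $p\,dx$ differ by $1$-forms on the base of size $O(|t|)$. Thus a neighbourhood of fixed size of $R$ in $X_t$ is an open subset of a torsor $E_R$ under $\Omega^1_R$.

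At each point of $R\cong\PP^1$ we use a coordinate $x$ centred there and obtained from a fixed one by a rotation of the sphere. Choose a small $r_0$ such that the discs $|x|\le4r_0$ about the nodes of the configuration on $R$ are disjoint.

\subsection{Necks}

Consider two coordinate systems, holomorphic in $t$, with $\sigma_t=dp\wedge dx=dq\wedge dy$. Suppose that for $t=0$ both are centred at a point where $\{p=0\}$ and $\{q=0\}$ cross transversely. Let $\mathcal R$ be the Banach space of bounded holomorphic functions on the disc of radius $r_0$. For $r\ll r_0$, let $\mathcal P$ be the space of holomorphic functions on $|x|>r/2$ with $\|P\|=\sup|x^2P|<\infty$.

\begin{Lemma}\label{lem:neck}
Let $r$ be small. For $\pi=(t,k,f,g)$ near $0$, where $k\in\CC$ and $f,g\in\mathcal R$, there are local coordinates $(u,v)$, a number $s$ and $P,P'\in\mathcal P$, all holomorphic in $\pi$, with the following properties.
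\begin{enumerate}
\item $s/k$ is a unit. For $\pi=0$ we have $(u,v)=(x,0)$ on $\{p=0\}$ and $(u,v)=(0,y)$ on $\{q=0\}$.
\item Let $G=uv-s$. In the regions $|u|\ge2r/3$ and $|v|\ge2r/3$, the \emph{neck} $\{G=0,\ |u|,|v|\le3r/2\}$ coincides respectively with the graphs
\[
p=f+k/x+P\qquad\text{and}\qquad q=g-k/y+P'.
\]
\item $P=k\Phi(\pi)$ with $\Phi(0)=0$. The derivative of $\Phi$ at $0$ with respect to $(f,g)$ is $(\alpha f(0)+\beta g(0))x^{-2}$, where $\beta\neq0$ and $\alpha,\beta$ do not depend on $r$. The symmetric statement holds for $P'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The functions $\xi=q-g(y)$ and $\eta=p-f(x)$ are coordinates on a fixed neighbourhood. We regard $x,y$ as functions of $(\xi,\eta)$ and the parameters. In the Banach algebra of Laurent series that converge absolutely on the circle of radius $2r$, let $[\ ]_+$ be the projection onto the positive powers. We solve
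\[
[x(a(u),b(s/u))]_+=u,\qquad [y(a(s/v),b(v))]_+=v
\]
for series $a,b$ with positive powers only. When $s,t,f,g$ vanish, the inverses of $x(\cdot,0)$ and $y(0,\cdot)$ are a solution, and the linearisation is multiplication by units. So the implicit function theorem applies. Define $(u,v)$ by $\xi=a(u)$ and $\eta=b(v)$.

On $uv=s$ we have $x=u+x_0+O(s)$ for $|u|\geq r/4$, where $x_0=x(0,0)$, and the only positive power in this series is $u$. It therefore extends to a univalent function on $|u|>r/3$. Hence $\eta=b(s/u)$ is a holomorphic function of $x$ on $|x|>r/2$ which vanishes at infinity. Write it as $k/x+P$. Then $k=b'(0)s$, and we use $k$ as a parameter in place of $s$. The other end is treated in the same way. Its residue is $-k$ by Stokes' theorem, since $p\,dx-q\,dy$ is exact.

To first order in $k$ we have $\eta=k/(x-x_0)$. So $\Phi=1/(x-x_0)-1/x$ when $k=0$. This gives (3), with $dx=\alpha\,dp+\beta\,dq$ at the origin.
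\end{proof}

\begin{Lemma}\label{lem:twonecks}
Let $\pi,\pi^*$ be near $0$, with the same $t$ and with $k\neq0$. Suppose that on the annuli $r\le|x|,|y|\le2r$ their graphs differ by $\Delta p\approx cx^{n-1}$ and $\Delta q\approx c'y^{-n-1}$, where $cc'\ne0$ and $n\in\{0,1\}$. Then $G^*\asymp cu^n$ on the neck of $\pi$, with constants independent of $r$.
\end{Lemma}

\begin{proof}
Near the boundary circle $|u|=3r/2$, the function $u^{-1}\partial G^*/\partial p$ is as close as we like to a fixed nonzero constant. So on this circle $G^*/u^n$ is within two percent of a constant $\asymp c$. On the other boundary circle the same holds for $v^nG^*=s^nG^*/u^n$, with some nonzero constant. The means of $G^*/u^n$ over the two circles agree, and we conclude by the maximum principle.
\end{proof}

\subsection{Words and junctions}

Fix a chart and a small absolute $r$. A \emph{word} is a finite or infinite walk without backtracking in the dual graph of the configuration. We view it as a path whose vertices $w$ are labelled by curves $R_w$, the \emph{letters}. Each half-edge $h$ at $w$ determines a point of $R_w$, with coordinate $x_h$. The opposite half-edge is denoted by $\bar h$. A \emph{flux} is a collection of numbers $k_h$ with
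\begin{equation}\label{eq:flux}
k_{\bar h}=-k_h,\qquad \sum_{h\text{ at }w}k_h=Z(R_w).
\end{equation}
We always assume $|t|,|k_h|\le K$, where $K$ is smaller than a suitable absolute constant.

Given small $P_h\in\mathcal P$, there is a unique holomorphic section of $E_{R_w}$ outside the discs $|x_h|\le r/2$ which has the form
\[
p=f_h+k_h/x_h+P_h,\qquad f_h\in\mathcal R,
\]
near each $h$ at $w$. Indeed $H^0(\Omega^1_{\PP^1})=0$, and by Stokes' theorem the obstruction in $H^1(\Omega^1_{\PP^1})=\CC$ is $\sum k_h-Z(R_w)$. Explicitly,
\[
f_h=f_h^0+\sum_{h'\neq h\text{ at }w}P_{h'}\,dx_{h'}/dx_h,
\]
where $f_h^0=O(K)$ depends only on $t$ and the flux. The graph of this section over the region $|x_h|\ge3r/4$ is the \emph{sheet} at $w$. The sheets are joined by necks as soon as
\begin{equation}\label{eq:glue}
P_h=k_h\Phi_h(t,k_h,f_h,f_{\bar h})\qquad\text{for all }h.
\end{equation}
On the ball $\sup\|P_h\|\le K$, the right hand side has norm $O(K|k_h|)$ and Lipschitz constant $O(|k_h|)$. So there is a unique solution. It is holomorphic in the flux and satisfies
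\begin{equation}\label{eq:size}
\|P_h\|=O(K|k_h|).
\end{equation}
Each equation involves only the half-edges at the two ends of one edge. Iterating the Lipschitz bound, we find:
\begin{equation}\label{eq:decay}
\parbox{.85\textwidth}{if two words and their fluxes agree up to distance $d$ from $h$, then their solutions at $h$ differ by at most $2^{-d}$.}
\end{equation}
If no flux vanishes, the sheets and necks form an immersed Riemann surface in $X$. At an edge of flux zero the equations decouple and the neck is a pair of discs.

We also need to join words from different charts of $X$.

\begin{Definition}
A \emph{junction} between two charts consists of a doubly infinite \emph{reference word} in each chart, with nowhere vanishing flux, and a point $o\in X$ such that
\begin{enumerate}
\item each of the two immersed curves passes through $o$ exactly once, and they are transverse there;
\item on each curve, $o$ lies on a sheet and outside its discs $|x_h|<3r_0$.
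\end{enumerate}
\end{Definition}

At a junction we use the two reference sheets as the sections $p=0$ and $q=0$. We then apply Lemma \ref{lem:neck}, without the parameter $t$, with a radius $r'$ in place of $r$. Given finitely many charts and junctions, we choose in this order a large $n_0$, a small $r'$ and a small $\delta$.

\begin{Definition}
An \emph{admissible tree} is either a single word, or a finite tree formed from words, its \emph{branches}, by adding edges of junction type. It carries a nowhere vanishing flux satisfying \eqref{eq:flux} and bounded by $K$. On a junction edge we require $|k_h|\le\delta$. Up to distance $1/\delta$ from such an edge there are no other junctions, the two branches agree with the reference words, and the fluxes are within $\delta$ of the reference fluxes.
\end{Definition}

Equations \eqref{eq:glue} can be solved on any admissible tree. Prescribe $P_h$ of norm at most $\delta$ on the junction half-edges, and solve the remaining equations as above. By \eqref{eq:decay}, $f_h=O(\delta)$ on the junction half-edges. So the junction equations are defined, and they form a contraction with Lipschitz constant $O(\delta)$. The estimate \eqref{eq:decay} remains valid. A finite admissible tree thus gives an immersion $\PP^1\to X$. Cutting the necks shows that its class is $\sum_wR_w$.

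Sheets and necks are called \emph{pieces}. We place them at the vertices and at the midpoints of the edges of the tree, and measure distances there. The \emph{box} of an edge is the region $|u|,|v|\le r$ (or $r'$), in the coordinates given by $k=f=g=0$. The \emph{core} of a neck is its part in the box. The core of a sheet is the closure of its part outside the boxes of its own edges. The cores cover the curve.

Two pieces are \emph{separated} if a neck lies strictly between them and, in case one of them is a junction neck, their distance is at least $n_0$. A sheet together with its necks is embedded. Moreover, for small $r'$ and $\delta$, the box of a junction misses all pieces within distance $n_0$ other than its neck and the two adjacent sheets. Therefore \emph{if distinct points of two cores have the same image in $X$, the two pieces are separated.}

\subsection{Switches}

A \emph{turn} of type $i\in\{1,2,3,4\}$ is the word $C_0AC_iB$, of class $F_i$. A \emph{switch} consists of two consecutive turns of distinct types, followed by $C_0$ and at distance more than $1/\delta$ from all junctions. We \emph{reverse} it by exchanging the two turns. This changes neither the class of the tree nor the flux outside the switch. The \emph{outer edges} of a switch are its first edge $C_0A$ and its last edge $BC_0$.

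Let $T,T^*$ be admissible trees related by reversing finitely many switches. Let $e$ be an outer edge of one of them, such that no reversed switch lies beyond $e$. For a piece $Y$ beyond $e$, let $G$ and $G^*$ be its equations for $T$ and $T^*$; for a sheet these have the form $p-p(x)$. Define the \emph{displacement} on $Y$ by $d_Y=|G^*|/|dG|$.

\begin{Proposition}\label{prop:switch}
Let $\theta>0$ be an absolute constant. For suitable choices of the constants above, the following hold.
\begin{enumerate}
\item If $Y$ is at distance $n$ from $e$, then $d_Y\ge(c\inf|k_h|)^{n+3}$. Here $c>0$ depends only on the charts, the junctions and $r'$, and it is absolute for a single word.
\item If $Y,Y'$ are separated and $Y$ lies between $e$ and $Y'$, then $\sup d_{Y'}\le\theta\inf d_Y$. If the two pieces lie on one branch we use the metric of its chart, and otherwise the metric of any of the charts.
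\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\Delta$ denote differences between the two solutions. We write $o(1)$ for errors $O(K)+O(\delta)$, where the first implied constant is absolute. For a vertex $w$ beyond $e$, let $h$ be its half-edge pointing towards $e$. The Lipschitz bound gives
\begin{equation}\label{eq:back}
\|\Delta P_{h'}\|=O(|k_{h'}|)\,\|\Delta P_h\|
\end{equation}
for all other half-edges $h'$ at or beyond $w$. We claim that
\begin{equation}\label{eq:cone}
\begin{gathered}
\|\Delta f_{\bar h}\|\asymp\Delta f_{\bar h}(0)\neq0,\\
\Delta P_h=c_wx_h^{-2}(1+o(1)),\qquad c_w=k_h\beta\,\Delta f_{\bar h}(0).
\end{gathered}
\end{equation}
The first line implies the second, by Lemma \ref{lem:neck}(3) and because $\|\Delta f_h\|=o(1)\|\Delta P_h\|$. By \eqref{eq:back}, the second line implies that the two sheets at $w$ differ by $c_wx_h^{-2}dx_h(1+o(1))$. The form $x_h^{-2}dx_h$ has no zeros on $\PP^1$. This gives the first line at each next vertex $w'$, with absolute constants, and it gives $c_{w'}\asymp kc_w$, where $k$ is the flux between $w$ and $w'$. Note that the errors do not accumulate.

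To start the induction, consider the letter $A$ or $B$ of the switch adjacent to $e$. Its other half-edge has the same flux $k$ in $T$ and $T^*$, but lies at different nodes. By \eqref{eq:size}, $\Delta f\,dx=k(\omega+O(K))$ on the disc at $e$, where $\omega$ has simple poles with residues $\pm1$ at these two nodes and no zeros. This proves \eqref{eq:cone}.

On the sheet at $w$ we now have $d_Y\asymp c_w$. The constants are absolute, except that the upper bound depends on $r'$ if $h$ is a junction half-edge. On the neck between $w$ and $w'$, Lemma \ref{lem:twonecks} applies with $n=1$ and gives
\[
d_Y\asymp\frac{|c_w||u|}{|u|+|v|}.
\]
This lies between $|c_{w'}|$ and $|c_w|$, up to constants that are absolute for an ordinary neck and independent of $r'$ for a junction. Statement (1) follows.

For (2), note that $|c_{w'}|\le|c_w|/2$ at every step. If a junction neck lies strictly between $Y$ and $Y'$, the ratio is $O(\delta)$. If not, but one of them is a junction neck, the ratio is $O(2^{-n_0})$ with a constant independent of $r'$. In the remaining case they lie on one branch with a neck between them, and the ratio is $O(K)$ with an absolute constant.
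\end{proof}

\section{Tangencies and triple points}\label{sec:random}

An immersed compact curve is birational onto a nodal curve if no two branches are tangent (or coincide) and no three pass through one point. We exclude these events by a counting argument. It starts with a discrete form of Sard's theorem, in the spirit of Yomdin's estimates for near-critical values \cite{yomdin}.

\begin{Lemma}\label{lem:sard}
Let $Q$ be large. Let $\mathcal G$ be a set of holomorphic functions on the unit disc, bounded by $1$, any two of which satisfy $|g-g^*|\ge e^{-Q}$ everywhere. Suppose that each $g\in\mathcal G$ has a zero $x_g$ with $|x_g|\le1/2$ and $|g'(x_g)|\le e^{-Q}$. Then $\#\mathcal G\le\exp(Q^{2/3})$.
\end{Lemma}

\begin{proof}
The function $\log|g-g^*|$ is harmonic and bounded by $Q$. Hence $(g-g^*)'=O(Q)(g-g^*)$ on $|x|\le3/4$. Cover $|x|\le1/2$ by $O(\varrho^{-2})$ discs of radius $\varrho=e^{-\sqrt Q}$, and consider the functions with $x_g$ in one such disc $U$.

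Take a subset of these of diameter at most $d$ in the supremum norm on $U$, where $d\ge e^{-Q}$. Let $g_0$ be one of its members, and let $P$ be the Taylor polynomial of $g_0$ of degree $\lfloor Q\rfloor$ at the centre of $U$. The $C^1$ error on $U$ is less than $\varrho d$. For each $g$ in the subset we get
\[
|P'(x_g)|\le\kappa=O(Qd),\qquad g-g_0=-P(x_g)+O(Q\varrho d)\ \text{ on }U.
\]
Suppose that some $P(x_g)$ is at distance at least $8\kappa\varrho$ from all critical values of $P$. Then $P$ has an inverse branch through $x_g$ on the disc of that radius. By Koebe's quarter theorem its image contains $U$, so $P(U)$ lies in this one disc. In any case the values $P(x_g)$ lie in at most $Q$ discs of radius $8\kappa\varrho$. So the subset splits into at most $Q$ subsets of diameter $O(Q\varrho d)\le\sqrt\varrho\,d$.

Starting from $d=2$, we reach singletons in at most $3\sqrt Q$ steps. Thus $\#\mathcal G=O(e^{2\sqrt Q}Q^{3\sqrt Q})$.
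\end{proof}

\subsection{Random trees}

A \emph{random tree} is a tree with a set of switches, no two sharing a turn, each reversed independently with probability $1/2$. All outcomes are required to be admissible. The random tree is \emph{$\lambda$-tame} if
\begin{itemize}
\item every path of length $\lambda$ contains one of the switches;
\item $|k_h|\ge e^{-\lambda}$ for all $h$ and all outcomes;
\item $\lambda$ is large in terms of the charts, the junctions and $r'$ (for a single word, larger than an absolute constant).
\end{itemize}
A member $Y$ of a pair or triple of pieces is \emph{$D$-movable} if there is a path of length $D$ starting at $Y$ such that, for each other member $Y'$, either $Y$ lies between the path and $Y'$, or $Y'$ is at distance at least $D$ from $Y$.

\begin{Proposition}\label{prop:prob}
Consider a $\lambda$-tame random tree and $D\ge\lambda^{100}$. Each of the following events has probability at most $\exp(-D^{1/20})$:
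\begin{enumerate}
\item the cores of two given separated pieces, one of them $D$-movable, are tangent at some point;
\item the cores of three given pairwise separated pieces, two of them $D$-movable, have a common point.
\end{enumerate}
\end{Proposition}

\begin{proof}
Call the pieces $Y_i$. If two of them lie on one branch, use the metric of its chart, and otherwise that of any chart. The equation of a piece satisfies $|dG|\ge e^{-\lambda}$ on the piece, and has $C^2$ norm at most $\lambda$ within distance $1/\lambda$ of the core. Hence there is a list of $e^{O(\lambda)}$ coordinate bidiscs, of size $\asymp e^{-3\lambda}$ and in finitely many directions, with the following property. If the cores pass through a common point, then in one of the bidiscs, rescaled to unit size, the pieces are graphs $y=y_i(x)$ over $|x|<1$ with $|y_i|\le1/4$, and the point lies over $|x|\le1/2$. If the equations then change by less than $e^{-10\lambda}$, the pieces remain graphs bounded by $1/2$, and $\Delta y_i\asymp e^{3\lambda}d_{Y_i}$ with absolute constants. We estimate the probabilities for one bidisc at a time.

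Suppose that $Y_1$ is movable, and let $m=\lceil D^{1/10}\rceil$ or $m=\lceil D^{1/2}\rceil$. Choose a \emph{window} of $m$ switches on its path, at distances between $m$ and $3\lambda m$ from $Y_1$. Condition on all other switches. We may assume that for some setting of the window the pieces are graphs as above. By \eqref{eq:decay} they are then graphs for all $2^m$ settings. For any two distinct settings,
\begin{equation}\label{eq:dom}
|\Delta y_1|\ge e^{-7\lambda^2m},\qquad|\Delta y_j|\le|\Delta y_1|/100\quad(j\ne1)
\end{equation}
on the whole disc. To see this, apply Proposition \ref{prop:switch} to the switch nearest to $Y_1$ at which the settings differ. For members at distance at least $D$, use instead \eqref{eq:decay}, which bounds their change by $2^{-D/2}$.

Take $m=\lceil D^{1/10}\rceil$ and $Q=D^{0.13}$. By \eqref{eq:dom}, Lemma \ref{lem:sard} applies to the functions $y_1-y_2$. So the probability that
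\begin{equation}\label{eq:tangent}
y_1(x)=y_2(x),\quad|y_1'(x)-y_2'(x)|\le e^{-Q}\quad\text{for some }|x|\le1/2
\end{equation}
is at most $2^{-m}\exp(Q^{2/3})\le2^{-m/2}$. Summing over the bidiscs proves (1).

For (2), let $\mu$ be the largest of the three numbers $|y_i'-y_j'|$ at a common point. Having bounded the probability of \eqref{eq:tangent}, we may assume $\mu\ge e^{-Q}$. At least two of the three numbers are $\ge\mu/2$, and two of the pieces are movable. So, after renumbering, $Y_1$ is movable and $|y_2'-y_3'|\ge\mu/2$. Cover $|x|\le1/2$ by $O(e^{4Q})$ discs of radius $e^{-2Q}$, and fix the numbering and one disc. Now use a window for $Y_1$ with $m=\lceil D^{1/2}\rceil$.

Suppose that two settings have such common points, over points $x$ and $x^*$ of this disc. Let $y_i$ and $\mu$ refer to the first setting. Since the second derivatives of the $y_i$ are bounded, at $x^*$ we have
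\begin{align*}
|\Delta y_2-\Delta y_3|&=|y_2-y_3|\ge\tfrac14\mu|x^*-x|,\\
|\Delta y_1-\Delta y_2|&=|y_1-y_2|\le2\mu|x^*-x|.
\end{align*}
So $|\Delta y_1-\Delta y_2|\le8|\Delta y_2-\Delta y_3|$, which contradicts \eqref{eq:dom}. Hence at most one setting occurs for each disc, and the total probability is $O(e^{4Q})2^{-m}$. Summing over the bidiscs proves (2).
\end{proof}

\begin{Lemma}\label{lem:movable}
Suppose that the tree has diameter at least $4D$ and that distinct leaves are at distance at least $4D$. Then every pair of pieces has a $D$-movable member. Every triple has two, unless it lies within distance $3D$ of a single leaf.
\end{Lemma}

\begin{proof}
Group the members into clusters by linking those at distance less than $D$. A cluster has diameter less than $2D$, and a member forming a cluster by itself is movable. The convex hull of a larger cluster has at least two endpoints. An endpoint is movable unless all paths leading from it away from the hull are shorter than $D$, in which case there is a leaf on that side within distance $D$. This happens for at most one endpoint. So each cluster contains a movable member. If a triple forms one cluster and this happens for an endpoint, then the triple lies within $3D$ of a leaf.
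\end{proof}

\subsection{The ends of a word}

Triples close to a leaf need a separate argument, for which we normalise the periods. Let $\KK$ be $\CC$ or $\RR$. Put $(\zeta_1,\dots,\zeta_4)=(1+i,1-i,-1+i,-1-i)$ if $\KK=\CC$, and take the real parts of these numbers if $\KK=\RR$. Let $\eps$ be a small absolute constant. A chart is \emph{good} if $|t|=O(\eps)$, $Z(M)\subset\KK$ and, up to errors less than $\eps/1000$,
\[
Z(A)=Z(B)=Z(C_0)=\eps/10,\qquad Z(F_i)=\eps\zeta_i\quad(1\le i\le4).
\]
Let $N=\sum_{i\le4}\ZZ F_i$. Since $\sum\zeta_i=0$, a good chart has a \emph{kernel vector} $b=\sum_{i\le4}b_iF_i\in N_\RR$ with $Z(b)=0$ and $|b_i-1|\le1/10$. We set
\[
n_\eps=\lceil\eps^{-1/4}\rceil,\qquad K=10n_\eps\eps,\qquad\BB=\{k\in\KK:|k-2n_\eps\eps|<n_\eps\eps\}.
\]
The \emph{running flux} on an edge of a word is the flux of its left half-edge. Passing a letter $R$ without a junction increases it by $Z(R)$.

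Let $n=\sum n_iF_i\in N$, with all $n_i>0$ and $n_i\le2n_j$. Divide its turns into blocks of at most eight, each starting with a switch of types $1,2$. Recall Steinitz's lemma: vectors in the plane of norm at most $1$ and sum zero can be ordered so that all partial sums have norm at most $2$. Apply it to the periods of the blocks minus their mean. We obtain a random word of class $n$, all of whose initial subwords have period within $O(\eps)$ of the interval $[0,Z(n)]$. We call it a \emph{segment}. If the running flux lies in $\BB$ at both ends of a segment, then $\eps\le|k_h|\le K$ along it.

The \emph{left end word} starts at a leaf with $n_\eps$ switches of types $1,2$. It continues with infinitely many segments, the sum of the classes of the first $j$ being a lattice point nearest to $100jb$. The \emph{right end word} is built from right to left in the same way, starting with a final letter $C_0$ preceded by $n_\eps$ switches of types $3,4$. The flux on an end word is determined by \eqref{eq:flux}. It satisfies $\eps/20\le|k_h|\le K$, and the running flux lies in $\BB$ along the segments.

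\begin{Lemma}\label{lem:end}
With probability at least $3/4$, the curve of an end word has no tangency and no triple point.
\end{Lemma}

\begin{proof}
By symmetry we treat the left end word. We first show that the pieces within distance $n_\eps$ of the leaf never form a triple point. Prefix the letters $C_1B$, with flux zero on the edge joining them to the leaf. The sheet at the leaf then consists of an ordinary sheet and one half of a degenerate neck. Define the \emph{type} of a sheet, or of a neck, to be the subword of length three, or four, centred at it.

Each point of $X$ sees at most two types. Outside the boxes it sees only sheets over one curve, and these have at most two types. In the box at $A\cap C_0$ it sees only necks, of types $BC_0AC_1$ and $BC_0AC_2$. In the box at $A\cap C_1$ it sees necks of one type and sheets of type $C_0AC_2$. The other boxes are similar.

It therefore suffices to show that distinct pieces of one type are disjoint. Their running fluxes differ by a nonempty sum $\kappa$ of periods $Z(F_1)$ and $Z(F_2)$, so $|\kappa|\ge\eps/2$. By \eqref{eq:size}, two such sheets differ by $\kappa\omega+O(K^2)$, where $\omega$ has two simple poles with residues $\pm1$ and no zeros. As $K^2=O(\eps^{3/2})$, the sheets are disjoint. For necks, the same estimate allows us to apply Lemma \ref{lem:twonecks} with $n=0$.

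Now the end word is $\lambda$-tame with $\lambda=O(\log(1/\eps))$. Consider a pair, or a triple not covered above, whose farthest member is at distance $d$ from the leaf. Lemma \ref{lem:movable} and Proposition \ref{prop:prob} apply with $D=\max(d,n_\eps)/4$. There are $O(d^2)$ such tuples for each $d$. The sum of the resulting probabilities tends to $0$ with $\eps$.
\end{proof}

\section{Nodal rational curves on K3 surfaces}\label{sec:proof}

Let $X$ and $\mathcal K$ be as in Theorem A. Three things remain to be done.
\begin{enumerate}
\item We find good charts on $X$ whose kernel vectors generate a cone containing $\mathcal K$.
\item We connect these charts by junctions.
\item We assemble a random tree of class $L$.
\end{enumerate}

\subsection{Charts}

Let $\Lambda=H^2(X,\ZZ)$, let $\Pi$ be the plane spanned by $\Re\sigma$ and $\Im\sigma$, and put $V=\Lambda\cap\Pi$ and $W=V^\perp\subset\Lambda$. Since the Picard rank is at most $19$, $V$ has rank at most one. If $V=0$, let $\KK=\CC$. Otherwise rescale $\sigma$ so that $\Re\sigma$ generates $V$, and let $\KK=\RR$. In both cases $\Pic(X)\subset W$, and $Z\colon W_\RR\to\KK$ is surjective with kernel $H^{1,1}(X,\RR)$. Let $\mathbf G=SO^0(W_\RR)$, acting trivially on $V$, and let $\Gamma\subset\mathbf G$ be the stabiliser of $\Lambda$.

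The even lattice $M\oplus V$ has rank at most $11$ and at most two positive squares, so it embeds primitively in $\Lambda$ \cite[Theorem 1.12.4]{nikulin}. Primitive vectors of equal square in $\Lambda$ are equivalent, so we may assume that the embedding is the identity on $V$. Choose a very general period $\sigma_0\perp M$ with $\sigma_0\bar\sigma_0=\sigma\bar\sigma$, subject to $\Re\sigma_0=\Re\sigma$ if $V\neq0$. Then $\sigma_0^\perp\cap\Lambda=M$. By surjectivity of the period map for K\"ahler pairs \cite[Chapter VIII]{bhpv}, the pair $(\sigma_0,\omega_0)$ comes from a surface $X_0$ as in Lemma \ref{lem:model}. Let $\omega$ be a K\"ahler class on $X$ with $\omega^2=\omega_0^2$. Replacing $\sigma_0$ by $\bar\sigma_0$ if necessary, we have $(\sigma,\omega)=g_1(\sigma_0,\omega_0)$ for some $g_1\in\mathbf G$. We now fix $X_0$, and with it $\eps$.

We use the following case of Ratner's theorem on unipotent flows \cite{ratner}. For the rationality of the orbit closure see \cite[Proposition 3.2]{shah}.

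\begin{Theoremx}[Ratner]
Let $\nu\in\mathfrak{so}(W_\RR)$ be nilpotent and contained in no proper Lie subalgebra defined over $\QQ$. For every subgroup $\Gamma'\subset\Gamma$ of finite index and every $s_0$, the set $\{\gamma\exp(s\nu):\gamma\in\Gamma',\,s\ge s_0\}$ is dense in $\mathbf G$.
\end{Theoremx}

The next lemma is the horocycle argument of \cite[Section 3]{erratum}, keeping track of the direction of the horocycle.

\begin{Lemma}\label{lem:ratner}
Let $\ell\in H^{1,1}(X,\RR)$ be isotropic with ample orthogonal projection to $\Pic(X)_\RR$, and let $\mathcal C$ be an open cone containing $\ell$. Every coset of a finite index subgroup of $\Gamma$ contains an element $\gamma$ such that $X$ has a good chart with classes $\gamma A,\gamma B,\gamma C_i$ and with kernel vector in $\mathcal C$.
\end{Lemma}

\begin{proof}
Let $\mathfrak h=\mathfrak{so}(H^{1,1}(X,\RR))$. By \cite[Theorem 2.1]{erratum}, a proper subalgebra of $\mathfrak{so}(W_\RR)$ containing $\mathfrak h$ has derived algebra $\mathfrak{so}(E^\perp\cap W_\RR)$, for a nonzero subspace $E\subset\Pi\cap W_\RR$. Since $\Pi\cap W=0$, it is not defined over $\QQ$. The nilpotent elements $\ell'\wedge w\in\mathfrak h$, with $\ell'$ isotropic and $w\in\ell'^\perp\setminus\RR\ell'$, form a connected analytic manifold that spans $\mathfrak h$. There are only countably many rational subalgebras. So after moving $\ell$ slightly we find $\nu=\ell\wedge w$ to which Ratner's theorem applies.

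Put $u_s=\exp(s\nu)$. It fixes $\sigma$. As $s\to\infty$, it moves every compact subset of the positive cone projectively towards $\ell$. In particular $u_s\omega$ has ample projection for large $s$, and so is K\"ahler.

Let $\mathcal U$ be the open set of $g\in\mathbf G$ near $1$ such that the deformation $X_t$ with period $g\sigma_0$ is good and $g\omega_0$ is K\"ahler on it. This set is non-empty, because the periods of $M$ define a submersion $\mathbf G\to\operatorname{Hom}(M,\KK)$ at $1$. Ratner's theorem gives $\gamma$ in the prescribed coset and arbitrarily large $s$ with $g=\gamma^{-1}u_sg_1\in\mathcal U$. Then $\gamma$ maps $(g\sigma_0,g\omega_0)$ to $(\sigma,u_s\omega)$. By the Torelli theorem it is induced by an isomorphism between $X_t$ and $X$. A kernel vector $b$ is mapped to $u_sg_1g^{-1}b$. Here $g_1g^{-1}b$ lies in a fixed compact subset of the positive cone of $X$, so the image lies in $\mathcal C$.
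\end{proof}

\begin{Proposition}\label{prop:charts}
There are good charts $j=0,\dots,m$ on $X$, with classes $A_j$, lattices $N_j\subset M_j\subset W$ and kernel vectors $b_j$, such that
\begin{enumerate}
\item $\mathcal K\setminus\{0\}$ lies in the interior of $\sum\RR_{\ge0}b_j$ in $H^{1,1}(X,\RR)$;
\item $\sum N_j=W$;
\item each $Z(N_j)$ is dense in $\KK$;
\item $M_j\cap M_0=0$ and $A_jA_0\neq0$ for $j\ge1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The group $\Gamma$ is Zariski dense. A polynomial over $\QQ$ that does not vanish at an element of $\Gamma$ does not vanish on a suitable congruence class of it. So in Lemma \ref{lem:ratner} we may also impose any non-empty Zariski open condition over $\QQ$ on $\gamma$. By Witt's theorem, the complex orbits of $N$ and $M$ are open in the Grassmannians of $W_\CC$. Hence (4) is such a condition, once chart $0$ has been chosen.

We show that (3) follows from such a condition. If $\KK=\RR$, then $W/\Pic(X)$ has rank at least two, and it suffices that the image of $\gamma N$ has rank at least two. Let $\KK=\CC$, and let $\Omega$ be the smallest rational space of alternating forms on $W$ whose real span contains $\Re Z\wedge\Im Z$. If $Z(\gamma N)$ is not dense, some nonzero real linear form on $\CC$ is integral on it. Then a sublattice of rank three in $\gamma N$ is mapped into a real line, and so is isotropic for all of $\Omega$. We exclude this for general $\gamma$.

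If $\Omega$ contains a form of rank at least four, we require this form to be nondegenerate on $\gamma N$. Otherwise all forms in $\Omega$ are decomposable. Then either they have a common rational linear factor, or $\Omega=\wedge^2E$ for a three-dimensional space $E$ of linear forms. The first case would give a rational vector in $\Pi$. In the second, we require $\gamma N_\QQ$ to surject onto the dual of $E$.

For (1), let $h$ be a real ample class. Since the Picard rank is at most $19$, there is $\tau\in H^{1,1}(X,\RR)$ orthogonal to $\Pic(X)$ with $\tau^2=-h^2$. The vectors $h\pm\tau$ are isotropic. The isotropic vectors close to them generate a convex cone with $h$ in its interior, because a supporting linear form at $h$ would vanish on both hyperplanes $(h\pm\tau)^\perp$. Finitely many of these vectors suffice, and they can be perturbed. Now use Lemma \ref{lem:ratner} and compactness.

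For (2), we add charts until $\sum N_j$ contains $eW$ for some integer $e>0$. The lattice $W$ contains two hyperbolic planes, and $F_1$ is isotropic with $F_1\cdot W=\ZZ$. The vectors with these two properties generate $W$, and they form one $\Gamma$-orbit by Eichler's criterion \cite[Proposition 3.3]{ghs}. So $W=\sum\gamma_iN$ for finitely many $\gamma_i\in\Gamma$. We add charts with $\gamma\equiv\gamma_i$ modulo $e$ on $W$.
\end{proof}

\begin{Lemma}\label{lem:junction}
For each $j\ge1$ there is a junction between the charts $0$ and $j$ whose reference fluxes lie in $\KK$ and are $O(\eps)$.
\end{Lemma}

\begin{proof}
We first work in one chart. For $i=5,6,7$, fix a half-infinite word $w_i$, consisting of $C_iB$ followed by turns, whose initial subwords have period $O(\eps)$. For $i\ne i'$, let $S_{ii'}(k)$ be the sheet at the central letter of $w_i^{-1}Aw_{i'}$, with flux $k$ on the half-edge towards $C_i$. The equations decouple at an edge of flux zero. So the section $S_{ii'}(0)$ does not depend on $i$, and $S_{ii'}(Z(A))$ does not depend on $i'$. Let $U_i\subset A$ be the disc of radius $4r_0$ about $A\cap C_i$. The following parts fit together to a $2$-cycle homologous to $A$:
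\begin{itemize}
\item $S_{76}(0)$ over $U_5$;
\item the union of the $S_{56}(k)$, for $k\in[0,Z(A)]$, over $\partial U_5$;
\item $S_{56}(Z(A))$ outside $U_5\cup U_6$, and $S_{57}(Z(A))$ over $U_6$.
\end{itemize}
Since $A_0A_j\neq0$, the cycles of the two charts meet. We obtain sheets $S(k)$ in chart $0$ and $S'(k')$ in chart $j$, with $k,k'\in\KK$, which meet at a point $o$ lying outside their discs $|x_h|<4r_0$.

We claim that they have no germ in common. Let $\Sigma,\Sigma'$ be the components of the curves of the two words that contain them. These are immersed Riemann surfaces, complete for the induced metric. If they shared a germ, analytic continuation would show that they have the same image. Since $M_0\cap M_j=0$, there is a closed $2$-form on $X$ that vanishes on a tubular neighbourhood of the configuration of chart $0$, and hence on $\Sigma$, and has integral $1$ on each of the ten classes of chart $j$. Its integral over $n$ consecutive sheets of $\Sigma'$, with their necks, is $n+O(1)$. It is exactly $n$ if these make up all of $\Sigma'$. This is a contradiction.

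By \eqref{eq:glue}, the derivative of $S(k)$ with respect to $k$ is $\omega+O(K)$, where $\omega$ has two simple poles with residues $\pm1$. It is therefore nowhere zero. So near $o$ the sheets $S(k)$ and $S'(k')$ are the level sets of holomorphic functions $k$ and $k'$. By the claim, the map $(k,k')$ is finite at $o$. Its branch curve does not contain an open subset of $\KK^2$. After moving $o$, we may thus assume that $(k,k')$ are local coordinates at $o$ and still take values in $\KK^2$ there.

Outside countably many values of $k$ and $k'$, no flux vanishes. Then $\Sigma$ does not share a germ with itself at two distinct points. Otherwise, by continuation, a general point of the sheet over the letter $C_i$ with $i\ge5$ would have two preimages, whereas this letter occurs only once. So for fixed $k$ only countably many points of $S(k)$ are multiple points of $\Sigma$, and likewise for $\Sigma'$. By Fubini's theorem, almost every nearby $(k,k')\in\KK^2$ gives a junction.
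\end{proof}

\subsection{The proof of Theorem A}

Fix the charts of Proposition \ref{prop:charts} and the junctions of Lemma \ref{lem:junction}, and then the constants $n_0,r',\delta$. Write $\|L\|=\sqrt{L^2}$. On $\mathcal K$ this is comparable to any norm.

\smallskip\noindent\emph{The shape of the tree.}
Truncate the two reference words of the $j$-th junction beyond distance $1/\delta$. Extend each by a bounded number of letters at both ends, so that it can be concatenated with turns. Then put $n_\eps$ pairs of turns of types $3,4$ in front, and $n_\eps$ pairs of types $1,2$ behind. We get words $J_j$ in chart $j$ and $J_j'$ in chart $0$, whose running flux starts and ends in $\BB$ and is bounded by $K/2$. After a shift by less than $\delta/4$, it vanishes nowhere. We call it the \emph{target flux}. Choose $0<\delta'<\delta/4$ so that these properties survive any change of at most $3\delta'$.

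Let $l$ be a large integer, specified below in terms of the charts and $\delta'$. Our tree has one branch in chart $0$, the \emph{trunk}, and $2l$ \emph{side branches} in each chart $j\ge1$. A side branch has the form
\[
(\text{left end})\ (\text{segment})\ J_j\ (\text{segment})\ (\text{right end}).
\]
The trunk has a left end, a right end and $2l$ copies of each $J_j'$, with a segment between any two consecutive ones. Each copy of $J_j'$ is joined by a junction edge to one side branch in chart $j$. The ends are the end words truncated after $D_2$ of their segments, where $D_2$ is independent of $L$ and specified below. We write $E$ for the number of leaves.

\smallskip\noindent\emph{The class and the flux.}
Let $\phi_j$ be the total class of the ends and the words $J,J'$ in chart $j$. Choose $\psi_j\in(N_j)_\RR$ with $Z(\psi_j)=Z(\phi_j)$. For large $L\in\mathcal K\cap\Pic(X)$, Proposition \ref{prop:charts}(1) gives
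\[
L-\sum_j(\phi_j-\psi_j)=\sum_j\tau_jb_j,\qquad0<\tau_j\asymp\|L\|.
\]
The vectors $\tau_jb_j-\psi_j\in(N_j)_\RR$ have sum $L-\sum\phi_j\in W$. By Proposition \ref{prop:charts}(2), there are $n_j\in N_j$ with the same sum, at a distance from these vectors bounded in terms of the charts alone. Hence
\[
L=\sum_j(\phi_j+n_j),\qquad|Z(\phi_j+n_j)|\le\rho,
\]
where $\rho$ does not depend on $l$, $D_2$ or $L$. We take $l\ge4\rho/\delta'$.

We distribute $n_j$ among the segments of chart $j$, in parts that are equal up to $O(1)$. Each part is then within $O(1)$ of a large multiple of $b_j$, so it is the class of a segment of length $\asymp\|L\|$. By Proposition \ref{prop:charts}(3), the periods of the parts can be made to approximate, to any fixed precision, any bounded values in $\KK$ with sum $Z(n_j)$.

For $j\ge1$, we use this freedom to give the side branches total periods close to
\[
\pm\frac{\delta'}2+\frac{Z(\phi_j+n_j)}{2l},
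\]
with each sign occurring $l$ times. These periods have modulus between $\delta'/4$ and $\delta'$. We also arrange that the running flux enters each $J_j$ within $\delta'$ of its target. On the trunk, we choose all segments but the last so that the same holds for each copy of $J_j'$.

Since $Z(L)=0$, the tree has a unique flux: $k_h$ is the period of the part of the tree on the side of $h$. The flux on a junction edge is, up to sign, the period of its side branch. So along the words $J,J'$ the flux stays within $2\delta'$ of the target. On the ends it equals the flux of the end words. In particular the running flux lies in $\BB$ at both ends of every segment. We have thus constructed a random tree of class $L$. It is $\lambda$-tame for some $\lambda$ independent of $L$ and $D_2$.

\smallskip\noindent\emph{Nodality.}
The tree has $O(\|L\|)$ pieces, and its leaves are at distance at least $c_1\|L\|$ from each other and from the junctions, for some $c_1>0$. For a pair or triple of pieces, let $d$ be the least number such that it lies within distance $d$ of a single leaf. If $d\geq4\lambda^{100}$, then Lemma \ref{lem:movable} and Proposition \ref{prop:prob} apply with $D=\min(d,c_1\|L\|)/4$. There are $O(Ed^2)$ tuples for each $d<c_1\|L\|$, and $O(\|L\|^3)$ tuples in all. So there is $D_1$, depending only on $E$ and $\lambda$, with the following property. For all large $L$, the probability of a tangency or triple point among the tuples with $d>D_1$ is at most $2^{-E-1}$.

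It remains to treat the pieces within distance $D_1$ of a leaf. Their cores form a compact immersed surface, for which the absence of tangencies and triple points is an open condition. For an infinite end word this condition holds with probability at least $3/4$, by Lemma \ref{lem:end}. By \eqref{eq:decay}, whenever it holds it is already forced by some finite initial part of the word. So we can choose $D_2$ such that at least half of the settings of the switches of a truncated end force the condition, whatever the rest of the tree is. These events are independent for the $E$ ends, so all of them occur with probability at least $2^{-E}$.

Therefore, with probability at least $2^{-E-1}$, the immersion $\PP^1\to X$ has no tangency and no triple point. Its image is then an integral nodal rational curve in $|L|$.

\smallskip\noindent\emph{The number of curves.}
The first segment of the trunk has at least $c_2\|L\|$ switches, for some $c_2>0$. Fix all other switches so that the conditional probability of success is at least $2^{-E-1}$. By Proposition \ref{prop:switch}(1), distinct settings give disjoint sheets at the first leaf of the trunk. The areas of these sheets are bounded below, so a curve in $|L|$ contains $O(\|L\|)$ of them. The number of distinct nodal rational curves obtained is thus at least a constant times $2^{c_2\|L\|}/\|L\|$. This proves Theorem A.\qed

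\end{document}
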